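\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\begin{document}

\title{Dupin hypersurfaces and the gradient catastrophe\\
in Hamiltonian systems of hydrodynamic type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dupin hypersurfaces of Lie sphere geometry correspond to linearly degenerate
Hamiltonian systems of hydrodynamic type, whose solutions are expected not to
break. We determine exactly for which numbers $n$ of components this is so.
For $n\le 3$ solutions of small amplitude have no gradient catastrophe. For
every $n\ge 4$ we give an explicit algebraic Hamiltonian, strictly hyperbolic
and linearly degenerate, for which compactly supported data of arbitrarily
small amplitude and of any prescribed finite smoothness break in finite time.
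Near the singular point the solution is discretely self-similar. The estimates
rest on a metric carried by the focal submanifolds of the Dupin hypersurface.
\end{abstract}

\section{Introduction}

A Hamiltonian system of hydrodynamic type with a positive definite metric has,
in flat coordinates, the form
\begin{equation}\label{sys}
u_t=f(u)_x=A(u)u_x,\qquad f=\nabla h,\quad A=\nabla^2h,\qquad u\in\R^n .
\end{equation}
It is symmetric, and $|u|^2/2$ is a strictly convex entropy. We assume that $h$
is smooth and that the eigenvalues $\lambda^i(u)$ of $A$ are distinct, and we
denote the unit eigenvectors by $e_i$. The system is {\it linearly degenerate}
(or weakly nonlinear) if $d\lambda^i(e_i)=0$ for all $i$.

Ferapontov \cite{F95}, \cite{F97} associated with (\ref{sys}) a hypersurface in
$E^{n+1}$, in such a way that Lie sphere transformations become reciprocal
transformations and linear degeneracy becomes the Dupin condition. For $n=3$ he
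showed that the nondiagonalizable linearly degenerate systems reduce to the
integrable 3-wave system. He obtained a similar reduction for homogeneous
isoparametric hypersurfaces; see also \cite{F94}. It is natural to ask how much
of this good behaviour is due to the Dupin condition alone.

The most basic property to be expected is the absence of breaking. According to
Majda's conjecture (\cite{Majda}, p.~89; see also \cite{FKK}), the derivatives
of a solution of a linearly degenerate system should stay finite as long as the
solution stays in a compact set of states. In one space dimension this is known
for two components \cite{RS}, for conservative systems in Riemann invariants
\cite{Serre}, and for data of small total variation \cite{Bressan}. Without a
restriction on the states, global existence can fail \cite{NS}. In three space
dimensions the conjecture was recently disproved for the Chaplygin gas
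\cite{3D}. The Hamiltonian class in one dimension is particularly rigid. Linear
degeneracy imposes $n$ third-order equations on the single function $h$, and
proper Dupin hypersurfaces are algebraic \cite{CCJ}, so a flux cannot be
fitted to a desired solution.

Let us call (\ref{sys}) {\it regular at $u_0$} if $u_0$ has a neighbourhood $U$
such that, for every $U$-valued $C^2$ solution on a strip $\R\times[0,T)$, the
derivative $u_x$ is bounded on bounded subsets of the strip.

\medskip
{\bf Theorem 1.} {\it For $n\le3$ every linearly degenerate system (\ref{sys})
is regular at every point. For each $n\ge4$ there is a real analytic linearly
degenerate system (\ref{sys}) which is not regular at $u=0$.}
\medskip

The first statement is a short consequence of the work of Pinkall, Tsarev and
Ferapontov. The second is the main result, and it has the following explicit
form. Put
\begin{equation}\label{LJ}
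\begin{gathered}
\Lambda={\rm diag}(\kappa_1,\dots,\kappa_4)={\rm diag}(-2,-1,1,2),\\
J=\frac1{\sqrt2}\begin{pmatrix}0&0&1&1\\0&0&1&-1\\-1&-1&0&0\\-1&1&0&0\end{pmatrix},
\end{gathered}
\end{equation}
and introduce the quadratic forms $\mu=\Lambda u\cdot Ju$ and
$\nu_\pm=\frac12(\Lambda u\cdot u\pm\Lambda Ju\cdot Ju)$. Let
\begin{equation}\label{ham}
h=\tfrac12\nu_+-\tfrac12\sqrt{(1-\nu_-)^2+\mu^2}.
\end{equation}

{\bf Theorem 2.} {\it Near $u=0$ the system with density (\ref{ham}) is strictly
hyperbolic and linearly degenerate. For every integer $m\ge2$ it has $C^m$
solutions on $\R\times[-1,0)$, compactly supported in $x$ and with arbitrarily
small $\sup|u|$, such that
$$
|u_x(0,t)|\ge \frac{c}{|t|},\qquad c>0,
$$
and $u(0,t)$ has no limit as $t\to0$.}
\medskip

For $n>4$ it suffices to add $\frac12\sum_{j>4}ju_j^2$ to $h$. Thus Majda's
continuation principle fails for Hamiltonian systems in every Sobolev space
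$H^s(\R)$, $s>3/2$. The solution depends on $m$, and we do not obtain
$C^\infty$ data.

The mechanism is as follows. For the density (\ref{ham}), the velocity
$\lambda^i$ contains a term $u_ju_k$ with $i,j,k$ distinct. Hence two
oscillating waves of families $j$ and $k$ can compress the characteristics of
family $i$, which amplifies the $i$-wave. A linear wave
$\cos(\e^{-2}\log|x+\kappa_it|)$ is singular along the ray $x=-\kappa_it$. We
arrange four such waves so that each is compressed, near its own ray, by two of
the others. For $t<0$ its singularity is then replaced by a zero of high order,
and only the point $x=t=0$ remains singular.

In sect.~2 we treat $n\le3$, and in sect.~3 we verify the Dupin condition for
(\ref{ham}). Self-similar solutions are constructed away from the four rays in
sect.~4 and are continued through a ray in sect.~5 and~6. Theorem~2 is proved in
sect.~7. We use freely the classical theory of diagonalizable quasilinear
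hyperbolic systems in two variables: the noncharacteristic Cauchy problem is
locally well posed, and a smooth solution persists while it is bounded in $C^1$
within the region of hyperbolicity \cite{Hor}. Here ``diagonalizable'' refers
only to the coefficient matrix.

\section{Systems with at most three components}

Equip $\R^2\oplus\R^n\oplus\R^2$ with the form $|\xi|^2+2\xi'\cdot\xi''$ on
triples $(\xi',\xi,\xi'')$. It has signature $(n+2,2)$. The vectors
$$
Y_1=(1,0;\ u;\ -\tfrac12|u|^2,\,-h),\qquad
Y_2=(0,1;\ f;\ h-u\cdot f,\,-\tfrac12|f|^2)
$$
span a null plane, and $dY_1$ is orthogonal to $Y_2$. They therefore define a
Legendre submanifold of Lie sphere geometry. Its curvature spheres are
$Y_2-\lambda^iY_1$ and its principal directions are $e_i$. So it is Dupin
precisely when (\ref{sys}) is linearly degenerate. The form $Y_1dx+Y_2dt$ is
closed on every solution. This is the correspondence of \cite{F95}, \cite{F97}.

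For $n\le2$ Riemann invariants always exist locally. For $n=3$ we use Pinkall's
theorem \cite{Pinkall}, \cite{CC}: a connected 3-dimensional Dupin Legendre
submanifold with three distinct curvature spheres either has local curvature
line coordinates, or is locally Lie equivalent to Cartan's isoparametric
hypersurface in $S^4$. Take for $U$ a small ball.

\medskip
{\it 1. There are Riemann invariants $R^i$.} Then $|du|^2=\sum H_i^2(dR^i)^2$,
where $\partial_j\log H_i=\partial_j\lambda^i/(\lambda^j-\lambda^i)$ for $j\ne i$
\cite{Tsarev}. Together with $\partial_i\lambda^i=0$ this shows that
$H_i(dx+\lambda^idt)$ is closed on solutions. So is
$dR^i=R^i_x(dx+\lambda^idt)$. Hence $R^i_x/H_i$ is constant along the
$i$-characteristics, and $u_x$ is locally bounded.

\medskip
{\it 2. Cartan's hypersurface.} Its null planes in $\R^5\oplus\R^{0,2}$ are
spanned by $(OD_1O^T,1,0)$ and $(OD_2O^T,0,1)$. Here $O\in SO(3)$, and $D_1,D_2$
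is an orthonormal basis of the traceless diagonal matrices. The Lie equivalence
gives a local diffeomorphism $u\mapsto O$ and takes $Y_1dx+Y_2dt$ to a closed
form
$$
\big(O(D_1dX+D_2dT)O^T,\ dX,\ dT\big),
$$
where $dX,dT$ are independent combinations of $dx,dt$ with coefficients
depending on $u$. For cyclic $(i,j,k)$ let $\xi_i$ be the difference of the
$j$-th and $k$-th diagonal entries of $D_1dX+D_2dT$. These forms are closed and
pairwise independent, and $\xi_1+\xi_2+\xi_3=0$.

Closedness gives $(O^TdO)_{jk}\wedge\xi_i=0$. These are the characteristic
equations of the system, so after renumbering $\xi_i=r_i(u)(dx+\lambda^idt)$
with $r_i\ne0$. Write $(O^TdO)_{jk}=w_i\xi_i$. Then $|w|$ is comparable to
$|u_x|$, and the Maurer--Cartan equations give Ferapontov's 3-wave system
\begin{equation}\label{3w}
dw_i\wedge\xi_i=w_jw_k\,\xi_j\wedge\xi_k .
\end{equation}
The three forms $\xi_j\wedge\xi_k$ coincide. Hence $\sum c_jw_j^2\xi_j$ is closed
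for any constants with $\sum c_j=0$.

For $c_j=r_j(u_0)$ the coefficient of $dx$ is positive definite in $w$. So, in a
trapezoid whose sides move inwards fast enough, the integrals of $|w|^2$ over
the sides and over the horizontal sections are bounded up to $t=T$. On an
$i$-characteristic the closed form $w_j^2\xi_j-w_k^2\xi_k$ restricts to
$(w_j^2+w_k^2)\xi_j$. Stokes' formula for the part of the trapezoid on one side
of this characteristic bounds $\int(w_j^2+w_k^2)|\xi_j|$ along it. By (\ref{3w})
we have $|dw_i|=|w_jw_k\xi_j|$ there, so $w_i$ is bounded. (This use of
transversal characteristics is standard for semilinear systems,
cf.~\cite{Tartar}.) The first statement of Theorem~1 is proved.

\section{A family of Dupin Hamiltonians}

The matrix $J$ is orthogonal and $J^2=-1$. With $w=e^{-\varphi J}u$ one has
$$
\tfrac12\Lambda w\cdot w-\tfrac12\cos2\varphi=
\tfrac12\nu_+-\tfrac12\big((1-\nu_-)\cos2\varphi+\mu\sin2\varphi\big).
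$$
So, for small $u$, the density $h$ is the value of the left side at its
nondegenerate critical point $\varphi$ near $0$. The graph of $f$ is therefore
\begin{equation}\label{graph}
u=e^{\varphi J}w,\qquad f=e^{\varphi J}\Lambda w,\qquad \mu(w)=\sin2\varphi .
\end{equation}
Sweeping out a Lagrangian submanifold by rotated level sets of a moment map is
a familiar device, cf.~\cite{Joyce}. The function $h$ is even, and
\begin{equation}\label{exp}
\begin{gathered}
h=-\tfrac12+\tfrac12\Lambda u\cdot u-\tfrac14\mu^2+O(|u|^6),\\
\mu=\sum_{j<k}\mu_{jk}u_ju_k,\qquad
\mu_{jk}=\mu_{kj}=(\kappa_j-\kappa_k)J_{jk}.
\end{gathered}
\end{equation}
In particular,
\begin{equation}\label{lam}
\lambda^i=\kappa_i-\tfrac12\Big(\sum_j\mu_{ij}u_j\Big)^2+O(|u|^4).
\end{equation}

{\bf Lemma 1.} {\it The system with density (\ref{ham}) is linearly degenerate.}
\medskip

{\it Proof.} By (\ref{lam}) and analyticity it suffices to consider a point
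where $\lambda=\lambda^i(u)$ is not an eigenvalue of $\Lambda$. Freeze the values
of $\lambda$ and $P=f-\lambda u$ at this point, and put
$B=(\Lambda-\lambda)^{-1}$. The eigenvector $e_i$ annihilates
$d\big(e^{\varphi J}(\Lambda-\lambda)w\big)$. Hence it is tangent to the curve
$w(\varphi)=Bz$, where $z=e^{-\varphi J}P$.

On this curve $\mu(w)=z\cdot JBz$. This quadratic form changes sign under
$z\mapsto Jz$, so $\mu(w(\varphi))$ is a linear combination of $\cos2\varphi$ and
$\sin2\varphi$. The function $\mu(w(\varphi))-\sin2\varphi$ has a double zero by
tangency, so it vanishes identically. Thus the curve lies on (\ref{graph}), and
$f-\lambda u=P$ along it. Differentiation shows that $\lambda^i=\lambda$ along
the curve. $\Box$

\section{Self-similar solutions away from the sonic rays}

From now on $h$ is given by (\ref{LJ}), (\ref{ham}). For $t<0$ put
$$
u=\e v(\zeta,\tau),\qquad \zeta=x/|t|,\qquad \tau=-\e^{-2}\log|t| .
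$$
The system becomes
\begin{equation}\label{ss}
v_\tau+\e^2\big(\zeta-A(\e v)\big)v_\zeta=0 .
\end{equation}
Since $A$ is even, we may and always do require {\it antiperiodicity}:
$v(\zeta,\tau+\pi)=-v(\zeta,\tau)$. The mean over $\tau\in\R/2\pi\mathbb Z$ is
denoted by $\av{\cdot}$. We regard $\zeta$ as the evolution variable, which is
possible away from the {\it sonic rays} $\zeta=\kappa_j$.

The parameter $\e$ tends to zero along a sequence, and we pass to subsequences
finitely many times. We may assume that $\e^{-2}\log|\kappa_i-\kappa_j|$ tends to
a limit $l_{ij}$ modulo $2\pi$ for all $i\ne j$. Put
$$
W^\e_j(\zeta,\tau)=v_j\big(\zeta,\ \tau+\e^{-2}L_j(\zeta)\big),\qquad
L_j=\log|\zeta-\kappa_j| .
$$

{\bf Lemma 2.} {\it Let $I$ be a component of
$\R\setminus\{\kappa_1,\dots,\kappa_4\}$. Let data be given at $\zeta_0\in I$
such that $W^\e(\zeta_0,\cdot)$ converges in $C^\infty$. Then on every closed
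interval in $I$ containing $\zeta_0$, bounded or not, the solution exists and is
smooth for small $\e$. On this interval $W^\e$ converges uniformly, with all
$\tau$-derivatives, to the solution of
\begin{equation}\label{env}
\partial_\zeta W_j+\frac{c_j}{(\zeta-\kappa_j)^2}\,\partial_\tau W_j=0,\qquad
c_j=-\frac12\sum_k\mu_{jk}^2\av{W_k^2}.
\end{equation}}

We call $W$ the {\it envelope} on $I$. Equation (\ref{env}) only translates each
$W_j$, so the $c_j$ are constant on $I$. The proof is the usual averaging
argument of weakly nonlinear optics \cite{MR}, \cite{JMR}.

\medskip
{\it Proof.} Write (\ref{ss}) as
$v_\zeta=\e^{-2}(\Lambda-\zeta)^{-1}v_\tau+N_\e(\zeta,v)v_\tau$. The matrix $N_\e$
is symmetric and smooth in $(\e,v)$. Together with its $v$-derivatives it is
$O((1+\zeta^2)^{-1})$, and
$$
N_0=(\Lambda-\zeta)^{-1}\,\nabla^2(\mu^2/4)\,(\Lambda-\zeta)^{-1}.
$$
The singular term drops out of the $H^k$ energy estimates in $\tau$. Stop the
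solution if $\max_j\|v_j\|_{C^1}$ exceeds its initial value by $1$. Up to that
point all $H^k$ norms are bounded uniformly, and
$\partial_\zeta W^\e=O((1+\zeta^2)^{-1})$ in these norms. Hence subsequences
converge.

Up to $O(\e^2)$, the derivative $\partial_\zeta W_j^\e$ is a sum of cubic
monomials in translates of the $W_k^\e$ and their derivatives. Expand the factors
in Fourier series. Each term carries a factor
$\exp\big(\sqrt{-1}\,\e^{-2}\sum_{k\ne j}n_k(L_j-L_k)\big)$, where $n_k$ is the
total frequency of the factors with index $k$. This tends weakly to zero in
$\zeta$ unless all $n_k$ vanish.

All frequencies are odd, so only monomials of even degree in each $W_k$,
$k\ne j$, can survive. The monomial $W_j^2\partial_\tau W_j$ does not occur, by
(\ref{exp}). The monomial $W_jW_k\partial_\tau W_k$ contributes
$W_j\av{W_k\partial_\tau W_k}=0$. The monomials $W_k^2\partial_\tau W_j$ give
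(\ref{env}). Since (\ref{env}) preserves the $C^1$ norms, the solution is not
stopped when $\e$ is small. $\Box$

\section{Focal coordinates and tangential estimates}

Fix $i$ and write $\lambda=\lambda^i(u)$. Put $P=f-\lambda u$ and
$S=h-\frac12\lambda|u|^2-P\cdot u$. Then
$$
dP=(A-\lambda)du-u\,d\lambda,\qquad dS=-u\cdot dP-\tfrac12|u|^2d\lambda .
$$
By Lemma~1 the functions $\lambda,P,S$ are constant along the $i$-th curvature
lines. Hence
\begin{equation}\label{G}
G=|(A-\lambda)du|^2=|dP|^2-2\,dS\,d\lambda
\end{equation}
is a Riemannian metric on the space of these lines, that is, on the focal
submanifold. At {\it every} point of a curvature line, the operator induced by
$A-\lambda$ on the quotient by $e_i$ is invertible and self-adjoint for this one
metric. We denote its inverse by $K$.

Use the coordinates $p_j=\e^{-1}P_j/(\kappa_j-\kappa_i)$, $j\ne i$, and
$\theta=v_i$. They are odd in $v$, and $p_j=v_j+O(\e^2)$. In expansions of
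coefficients, $O(\e^2)$ means $\e^2$ times a smooth function of
$(p,\theta,\e)$. We have
$$
\lambda=\kappa_i+\e^2q(p),\qquad q=q_0+O(\e^2),\qquad
q_0=-\tfrac12\Big(\sum_j\mu_{ij}p_j\Big)^2,
$$
$$
K=K_0+O(\e^2),\qquad K_0={\rm diag}\big((\kappa_j-\kappa_i)^{-1}\big),\qquad
\|K_0\|\le1 .
$$
After division by $\e^2$, the metric is $G(p)=G_0+O(\e^2)$ with $G_0$ constant
and diagonal. Put
$$
y=\e^{-2}(\zeta-\kappa_i),\qquad V=\zeta-\lambda=\e^2\big(y-q(p)\big),\qquad
D=\partial_\tau+V\partial_y .
$$
From now on ``characteristic'' means an integral curve of $D$. Equation
(\ref{ss}) reads $Dv=(A-\lambda)v_y$, which is equivalent to
\begin{equation}\label{S}
p_y=K(p,\theta)Dp,\qquad D\theta=\e^2\beta(p,\theta)\cdot p_y .
\end{equation}
To compute $\beta$, subtract from $v_y$ the multiple of $e_i$ that removes its
$i$-th component. The remaining components are $(1+O(\e^2))p_y$. Since
$\partial_i(-\mu^2/4)=\theta q_0+r_0$, where $r_0$ is a cubic form in the other
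three variables, we obtain
$$
\beta=\theta\nabla q_0(p)+\nabla r_0(p)+O(\e^2).
$$

We shall also use the truncated system
\begin{equation}\label{T}
p_y=K\big(p,\psi(\alpha)\theta\big)Dp,\qquad
D\theta=\e^2\chi(\theta)\beta(p,\theta)\cdot p_y,\qquad D\alpha=\e^2 .
\end{equation}
Here $\chi$ and $\psi$ are smooth with values in $[0,1]$. The function $\chi$ is
even, equals $1$ for $|\theta|\le M$ and vanishes for $|\theta|\ge M+1$. The
function $\psi$ vanishes for $\alpha\le1$ and equals $1$ for $\alpha\ge2$. The
extra unknown $\alpha$ is $\pi$-periodic.

Put $Z_l=D^lp$. We have $\partial_yD=D\partial_y+V_y\partial_y$ and
$V_y=\e^2(1-\nabla q\cdot KZ_1)$. For either system, induction gives
\begin{equation}\label{Z}
\partial_yZ_l=KZ_{l+1}+\e^2F_l .
\end{equation}
Here $F_0=0$, and $F_l$ is a polynomial in $Z_1,\dots,Z_l$ of weight at most
$l+1$, where $Z_j$ has weight $j$. Its coefficients are smooth functions of
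$p,\theta,\alpha,\e$, bounded when $p$ and $\theta$ are.

Consider a band swept out by $\pi$-periodic curves
$\Gamma_\sigma:\ y=y(\sigma,\tau)$, $\sigma\ge0$, and put
$$
E_k(\sigma)=\sum_{l\le k}\int_{\Gamma_\sigma}|Z_l|_{G_0}^2\,d\tau .
$$

{\bf Lemma 3.} {\it Given $E$ and $M$, the following holds for all sufficiently
small $\delta$ and $\e$. Let a smooth solution of (\ref{S}) or (\ref{T}) in the
band satisfy
$$
|\theta|\le M+1,\qquad |y_\tau-V|\le\tfrac19,\qquad
\e^2\!\int\max_\tau|y_\sigma|\,d\sigma\le3\delta,\qquad E_2(0)\le E .
$$
Then $E_2(\sigma)\le2E+1$ and $|p|+|Z_1|\le C_0$, where $C_0$ depends on $E$
only. For $l\ge2$, $|Z_l|$ is bounded in terms of $l$, $M$, $E$ and
$E_{l+1}(0)$.}
\medskip

No derivative of $\theta$ transversal to $D$ enters these bounds. Symmetrizers
that are constant along a linearly degenerate field, and tangential estimates
based on them, go back to \cite{Sev}, \cite{CG}.

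\medskip
{\it Proof.} Put $b_l=G(Z_l,KZ_l)$. Since $K$ is self-adjoint and $G$ does not
depend on $\theta$, equation (\ref{Z}) gives, as long as $p$ is bounded,
$$
\big|\partial_y\big(G(Z_l,Z_l)-Vb_l\big)-\partial_\tau b_l\big|
\le C\e^2\big((1+|Z_1|)|Z_l|^2+|Z_l||F_l|\big).
$$
Integrate the forms $(G(Z_l,Z_l)-Vb_l)d\tau+b_l\,dy$, $l\le k$, over
$\Gamma_\sigma$ and call the sum $\tilde E_k$. Then
$\frac78E_k\le\tilde E_k\le\frac98E_k$, and Stokes' formula gives
\begin{equation}\label{En}
|\tilde E_k'|\le C\e^2\max|y_\sigma|
\Big((1+\max|Z_1|)E_k+E_k^{1/2}\sum_{l\le k}\|F_l\|_{L^2}\Big).
\end{equation}
Along $\Gamma_\sigma$ we have
\begin{equation}\label{along}
\frac{dZ_l}{d\tau}=Z_{l+1}+(y_\tau-V)(KZ_{l+1}+\e^2F_l).
\end{equation}
Therefore $\max|Z_l|\le CE_{l+1}^{1/2}+\e^2\|F_l\|_{L^1}$ with an absolute
constant $C$.

While $E_2\le2E+2$, this bounds $|p|+|Z_1|$ by a constant $C_0(E)$ for small
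$\e$. The bracket in (\ref{En}) with $k=2$ is then bounded in terms of $E$ and
$M$. For small $\delta$, continuity gives $E_2\le2E+1$.

Let $k\ge3$ and suppose that $E_{k-1}$ and $Z_0,\dots,Z_{k-2}$ are bounded. By
the bound on the weights, $\max|Z_{k-1}|$ and $\|F_l\|_{L^2}$, $l\le k$, are at
most $C(1+E_k^{1/2})$. Gronwall's inequality then bounds $E_k$, and hence
$Z_{k-1}$. $\Box$

\section{Passage through a sonic ray}

Fix $m\ge2$ and a number $\gamma$ with
\begin{equation}\label{gam}
\frac{m+1}{m+2}<\gamma<1 .
\end{equation}
Let $I$ and $I'$ be the two intervals adjacent to $\kappa_i$, and let a sequence
of solutions have an envelope $W$ on $I$. For $j\ne i$ the function $W_j$ extends
to $\zeta=\kappa_i$ by (\ref{env}). Put
$$
p^0_j(y,\tau)=W_j\Big(\kappa_i,\ \tau-l_{ij}-\frac y{\kappa_i-\kappa_j}\Big),
\qquad q^0(y,\tau)=q_0\big(p^0(y,\tau)\big).
$$

{\bf Lemma 4.} {\it Suppose that, for some $c$ and $\omega\ne0$,
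\begin{equation}\label{tune}
\av{q^0}(y)=c+\frac\gamma\omega\sin\omega(y-c),
\end{equation}
and let $a\ge0$. Then there is $\delta>0$ such that, along a subsequence, the
solutions continue through $|\zeta-\kappa_i|\le\delta$ as $C^m$ solutions bounded
uniformly in $\e$. The continuations have an envelope $W'$ on $I'$. For $j\ne i$
one has $W'_j=W_j$ at $\zeta=\kappa_i$, and $W_i'$ is a translate of
$a\cos\tau$.}
\medskip

{\it Proof.} We take $I$ to the left of $\kappa_i$. The other case differs only
in the direction of $y$.

Consider a line $\zeta=\kappa_i-\delta$ with $\delta\le1/30$ fixed. By Lemma~2
and (\ref{along}), the $j$-th component of $Z_l$ on it differs by $o(1)$ from a
translate of
\begin{equation}\label{init}
\Big(\frac{\kappa_j-\kappa_i}{\kappa_j-\zeta}\Big)^l\partial_\tau^lW_j .
\end{equation}
So all $E_k$ are bounded there, and for small $\e$ we have $E_2\le E^0$ with
$E^0$ independent of $\delta$. Let $C_0$ be the constant of Lemma~3 for
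$E=2E^0+2$. The other constants are chosen in the order $Y,\ M,\ \delta,\ \e$.
We take $Y$ so large that $|q|\le Y/100$ and $|q^0|\le Y/100$. Then also
$|c|\le Y/100$.

\medskip
{\it 1. Estimates along characteristics.} In this step we consider a solution
that satisfies the conclusions of Lemma~3, with bounds independent of $\e$, and
also
\begin{equation}\label{close}
|p-p^0|+|Z_1-p^0_\tau|=o(1)\qquad\mbox{for }|y|\le Y .
\end{equation}
Put $Q=\nabla q_0(p)\cdot K_0Z_1$ and $R=\nabla r_0(p)\cdot K_0Z_1$. While
$|\theta|\le M$,
\begin{equation}\label{th}
D\theta=\e^2(Q\theta+R)+O(\e^4),\qquad V_y=\e^2(1-Q)+O(\e^4).
\end{equation}
The functions $Q$ and $R$ are bounded in terms of $C_0$, and they are uniformly
Lipschitz in $y$ by (\ref{Z}). Moreover $Q=\partial_yq_0(p)+O(\e^2)$, and $R$ is
antiperiodic, so that $\av R=0$.

If $F(y,\tau)$ is periodic in $\tau$, bounded, and Lipschitz in $y$, then along
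any curve
\begin{equation}\label{avg}
\Big|\int(F-\av F)\,d\tau\Big|\le C\Big(1+\int|dy|\Big).
\end{equation}
This follows by differentiating a periodic $\tau$-primitive of $F-\av F$ along
the curve.

Consider first an arc of a characteristic in $Y\le|y|\le\delta\e^{-2}$; here
(\ref{close}) is not needed. On it $y$ is monotone and $\e^2d\tau=dy/(y-q)$. So
the terms $O(\e^4)$ in (\ref{th}) have integrals $O(\e^2|\log\e|)$. By
(\ref{avg}) and an integration by parts,
$$
\e^2\!\int Q\,d\tau=\int\frac{\av{q_0(p)}'}{y}\,dy+O(Y^{-1})+O(\delta)+o(1)
=O(Y^{-1})+O(\delta)+o(1).
$$
The constant in $O(Y^{-1})$ depends only on $C_0$. We fix $Y$ so that this term
is at most $1/2$. For small $\delta$ and $\e$ we then have
$|\e^2\int Q\,d\tau|\le1$. Integration by parts as in (\ref{avg}) also shows
that the integral of $\e^2R$ against the integrating factor
$\exp(-\e^2\int Q\,d\tau)$ is $O(\delta)+o(1)$. Hence on the arc
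\begin{equation}\label{far}
|\theta|\le3|\theta_{\rm end}|+1,
\end{equation}
where $\theta_{\rm end}$ is the value at the outer end.

Next consider $|y|\le Y$, and use the slow time $s=\e^2\tau$. No characteristic
leaves this strip in the backward direction. By (\ref{close}), and by
(\ref{avg}) applied to $q^0$, on bounded intervals of $s$ a characteristic is
$o(1)$-close to a solution of
$$
\frac{dy}{ds}=g(y):=y-\av{q^0}(y).
$$
By (\ref{tune}) we have $g(c)=0$ and $g'\ge1-\gamma$. So, given a neighbourhood
of $c$, for small $\e$ every backward characteristic enters it within a bounded
slow time and stays in it. Also $Q=q^0_y+o(1)$ and $\av{q^0}'(c)=\gamma$. Using
(\ref{avg}) once more, we find for every $\eta>0$, for small $\e$, and for every
arc of slow duration $s$,
\begin{equation}\label{rate}
\Big|\e^2\!\int Q\,d\tau-\gamma s\Big|\le\eta s+C_1,\qquad
\Big|\int V_y\,d\tau-(1-\gamma)s\Big|\le\eta s+C_1 .
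\end{equation}
The constant $C_1$ depends only on $\eta$, $Y$ and $p^0$. By (\ref{gam}) we can
fix $\eta$ so that
\begin{equation}\label{eta}
2\eta<1-\gamma,\qquad (m+2)\eta<\gamma-(m+1)(1-\gamma).
\end{equation}

Thus the equation for $\theta$ is exponentially stable backwards. Suppose that
$|\theta|\le a_0:=a+\max|W_i|+1$ on $|y|=\delta\e^{-2}$. Then (\ref{far}),
(\ref{rate}) and variation of constants give, on all backward characteristics,
\begin{equation}\label{M}
|\theta|\le e^{C_1}\Big(3a_0+1+\frac2\gamma(\sup|R|+1)\Big).
\end{equation}
The right side has a bound independent of $M$, and we fix $M$ larger than this
bound. By continuity, the assumption $|\theta|\le M$ is then never violated. Now
we fix $\delta$ small enough for Lemma~3 and for (\ref{far}).

Finally, (\ref{Z}) implies
\begin{equation}\label{tr}
\big((\kappa_j-\zeta)\partial_y-\partial_\tau\big)(Z_l)_j=O(\e^2),\qquad l=0,1 .
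\end{equation}
So $(Z_l)_j$ changes by $O(|\Delta\zeta|)$ along the curves
$\tau-\e^{-2}L_j={\rm const}$. This uses only Lemma~3, and it is how
(\ref{close}) will be verified.

\medskip
{\it 2. From $I$ to a periodic characteristic.} Solve (\ref{S}) from
$y=-\delta\e^{-2}$ to $y=-Y$, taking the lines $y={\rm const}$ as the curves
$\Gamma_\sigma$. They are noncharacteristic. Lemma~3 and (\ref{far}) bound $Z_l$
and $\theta$. The derivative $\theta_y$ satisfies a linear equation with bounded
coefficients along characteristics. So the solution reaches $y=-Y$.

Beyond this line let $\Gamma_\sigma$ be its image under the backward flow of $D$
for time $\sigma$. In the variables $(\sigma,\tau)$ we have
$D=\partial_\tau-\partial_\sigma$, and with $\rho=y_\sigma=y_\tau-V$ the
equations are
$$
p_\sigma=\rho KDp,\qquad D\theta=\e^2\beta\cdot KDp,
$$
$$
D\rho=\e^2\rho\,(1-\nabla q\cdot KDp),\qquad Dy=V .
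$$
Initially $y=-Y$ and $\rho=-V>0$. For small $\rho>0$ this is a hyperbolic system
for $(p,\theta,\rho,y)$. It preserves the relation $\rho=y_\sigma$, because
$D(y_\sigma-\rho)=\e^2(y_\sigma-\rho)$. Suppose that on some interval of $\sigma$
\begin{equation}\label{rho}
0<\rho\le4Ye^{C_1}\e^2\exp\big(-\tfrac12(1-\gamma)\e^2\sigma\big),\qquad
|\theta|\le M .
\end{equation}
Then Lemma~3 applies to the whole band starting at $y=-\delta\e^{-2}$. Use
(\ref{tr}) to compare $p$ and $Z_1$ with their values (\ref{init}) on a line
$\zeta=\kappa_i-\delta'$, where $0<\delta'<\delta$. The left side of
(\ref{close}) is then $O(\delta')+o(1)$. Since $\delta'$ is arbitrary,
(\ref{close}) holds.

Step~1 now applies. Since $D\rho=V_y\rho$, the estimates (\ref{rate}) and
(\ref{M}) strictly improve (\ref{rho}). The derivatives $\theta_y$ and
$\rho_\sigma$ satisfy, successively, linear equations along characteristics, and
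they stay bounded for bounded $\sigma$. Hence the solution exists for all
$\sigma$.

By (\ref{rho}) the curves $\Gamma_\sigma$ converge to a $\pi$-periodic curve
$y=y_*(\tau)$ with $y_*'=V$. Step~1 gives $y_*=c+o(1)$. The functions $Z_l$ are
Lipschitz and extend to this curve. By (\ref{along}) their traces are
$p_*^{(l)}(\tau)$, where $p_*$ is the trace of $p$. These traces are bounded
uniformly in $\e$.

\medskip
{\it 3. From the periodic characteristic to $I'$.} On this side $p$ is
prescribed on $y=y_*$, while $\theta$ is to be prescribed on the line
$y=\delta\e^{-2}$:
\begin{equation}\label{exit}
\theta=a\cos(\tau-\e^{-2}\log\delta).
\end{equation}
We solve this two-point problem by shooting with the truncated system. For
small $b>0$ solve (\ref{T}) with the data
$$
p=p_*(\tau),\qquad \theta=\vartheta(\tau),\qquad \alpha=0\qquad
\mbox{on }y=y_*(\tau)+b,
$$
where $\vartheta$ is smooth and antiperiodic with $|\vartheta|\le M$. The cutoff
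$\chi$ ensures $|\theta|\le M+1$. Near the initial curve $K$ does not involve
$\theta$, and on the curve $y_\tau-V=-\e^2b$. So (\ref{along}) gives
$Z_l=p_*^{(l)}+O(\e^2)$ there, independently of $\vartheta$. In particular
$E_2\le2E^0+2$. In this step $o(1)$ refers to $\e,b\to0$ and is uniform in
$\vartheta$.

We need curves $\Gamma_\sigma$ transversal to $D$. Put $d=y-y_*-b$ and
$$
z=d+\e^2\chi_1(d)\int_0^\tau\big(\Delta-\av\Delta\big)\,d\tau,\qquad
\Delta(d,\tau)=q^0(c+d,\tau)-q^0(c,\tau).
$$
Here the cutoff $\chi_1$ equals $1$ for $d\le Y/2$ and $0$ for $d\ge Y$. Note
that $z=d\,(1+O(\e^2))$. We use the level curves of $z$ for
$0\le z\le2\delta\e^{-2}$. As long as the solution exists, Lemma~3 applies, and
(\ref{close}) follows from (\ref{tr}).

We have $Dd=\e^2\big(b+d-q(p)+q(p_*)\big)$. For $d\le Y/2$, integration of
$\partial_yq(p)$ from the initial curve gives $q(p)-q(p_*)=\Delta+o(1)d$. Hence
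$$
Dz=\e^2\big(b+g(c+d)+o(1)(b+d)\big).
$$
For $d\ge Y/2$ the term $d$ dominates all terms containing $q$ or $q^0$. So
everywhere
\begin{equation}\label{Dz}
C^{-1}\e^2(b+z)\le Dz\le C\e^2(b+z).
\end{equation}
The curves therefore remain noncharacteristic. The derivatives $\alpha_y$ and
$\theta_y$ satisfy linear equations along characteristics. Consequently the
solution exists on the whole band. Every characteristic runs from the initial
curve to the line $y=\delta\e^{-2}$, in a time bounded in terms of $\e$ and $b$.

Keep $p$ and $\alpha$, and solve the ordinary differential equation
$$
D\tilde\theta=\e^2\chi(\tilde\theta)\,\beta(p,\tilde\theta)\cdot
K\big(p,\psi(\alpha)\tilde\theta\big)Z_1
$$
backwards from the data (\ref{exit}). It has the form (\ref{th}), so
$|\tilde\theta|\le M$ by Step~1. Let $T\vartheta$ be the trace of $\tilde\theta$
on the initial curve. It is antiperiodic. The linear equations for $\alpha_y$
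and $\tilde\theta_y$ along characteristics have coefficients and data bounded
independently of $\vartheta$. Hence $T\vartheta$ has a Lipschitz constant
depending only on $\e$ and $b$.

Let $\mathcal F_N$ denote the Fej\'er mean. The map $\mathcal F_NT$ is continuous
on the compact convex set of antiperiodic trigonometric polynomials of degree at
most $N$ bounded by $M$, and it preserves this set. By Brouwer's theorem it has a
fixed point $\vartheta_N$. The Lipschitz bound gives
$\vartheta_N-T\vartheta_N\to0$ uniformly as $N\to\infty$. Since $\theta$ and
$\tilde\theta$ solve the same equation along characteristics, we can choose
$N=N(\e,b)$ so that $|\theta-\tilde\theta|\le b$.

Now fix $\e$ and let $b\to0$. The $Z_l$ are uniformly bounded and Lipschitz, so
they converge along a subsequence. By (\ref{Dz}), $\alpha\to\infty$ locally
uniformly in $y>y_*$. Continuous dependence for ordinary differential equations
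shows that $\tilde\theta$, and hence $\theta$, converges locally uniformly there.
In the limit both cutoffs are inactive. We obtain a solution of (\ref{S}) and
(\ref{Z}) on $y_*<y\le\delta\e^{-2}$ that satisfies (\ref{exit}), the bound
$|\theta|\le M$, and all the estimates above. By (\ref{Dz}) with $b=0$, all its
characteristics reach the line $y=\delta\e^{-2}$.

This solution is smooth. Indeed, suppose that $\theta$ and all $Z_l$ are $C^k$,
$k\ge0$. Then all $Z_l$ are $C^{k+1}$, by (\ref{Z}) and $DZ_l=Z_{l+1}$. The
equation along characteristics, with the smooth data (\ref{exit}), then makes
$\theta$ of class $C^{k+1}$.

\medskip
{\it 4. Smoothness across $y=y_*$.} Here $\e$ is fixed. Put
$\theta_k=\partial_y^k\theta$. Differentiating (\ref{S}) and using (\ref{Z}), we
get for $k\ge1$
\begin{equation}\label{thk}
D\theta_k=\big(\e^2Q+O(\e^4)-kV_y\big)\theta_k+H_k .
\end{equation}
The coefficient of $\theta_k$ is a smooth function of $p,\theta,Z_1$, and $H_k$ is
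a smooth function of $\theta_0,\dots,\theta_{k-1}$ and $Z_0,\dots,Z_{k+1}$.

Let $k\le m+1$. By (\ref{rate}) and (\ref{eta}), the integral of this coefficient
over an arc of slow duration $s$ in $|y|\le Y$ is at least $c's-C$, with $c'>0$.
Integrating backwards from $|y|=Y$, we see by induction that
$\theta_0,\dots,\theta_{m+1}$ are bounded on both sides of $y_*$. Hence
$\theta_0,\dots,\theta_m$ are Lipschitz on each side. Their traces on $y_*$ are
periodic solutions of the equation for $\theta$ and of (\ref{thk}).

The traces of $Z_l$ from the two sides are both $p_*^{(l)}$. So the difference of
the two traces of $\theta$ solves a homogeneous linear equation with coefficient
$\e^2Q+O(\e^4)$. This coefficient has positive mean by (\ref{rate}). The
difference is periodic, hence zero. The same argument applies successively to
$\theta_1,\dots,\theta_m$. Every derivative of $(p,\theta)$ of order at most $m$
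is a smooth function of $y$, $\theta_0,\dots,\theta_m$ and the $Z_l$. Therefore
the two solutions together form a $C^m$ solution.

\medskip
{\it 5. The new envelope.} On $\zeta=\kappa_i+\delta$ all $\tau$-derivatives of
$(p,\theta)$ are bounded uniformly in $\e$, by (\ref{exit}), (\ref{along}) and
Lemma~3. Along a subsequence, Lemma~2 gives an envelope $W'$ on $I'$, with
$W'_i=a\cos\tau$ on this line. By uniqueness, the solution of Lemma~2 coincides
with ours for $\kappa_i+\delta'\le\zeta\le\kappa_i+\delta$. For $j\ne i$,
(\ref{tr}) gives
$$
W_j'(\kappa_i+\delta',\cdot)-W_j(\kappa_i-\delta',\cdot)=O(\delta').
$$
Letting $\delta'\to0$ completes the proof. $\Box$

\section{Construction of the breaking solution}

We use envelopes $W_j=a_j\cos(\tau-\varphi_j(\zeta))$. Call $\{1,2\}$ and
$\{3,4\}$ {\it opposite} pairs. By (\ref{LJ}), $\mu_{jk}=0$ within a pair, and
$\mu_{jk}^2=\frac12(\kappa_j-\kappa_k)^2$ for opposite indices. Equation
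(\ref{env}) becomes
\begin{equation}\label{ph}
\varphi_j'=\frac{c_j}{(\zeta-\kappa_j)^2},\qquad
c_j=-\frac18\sum_{k\ {\rm opposite\ to}\ j}(\kappa_j-\kappa_k)^2a_k^2 .
\end{equation}
At the ray $\kappa_i$, let $\{j,k\}$ be the pair opposite to $i$. Then
$$
\av{q^0}=c_i-\tfrac12\mu_{ij}\mu_{ik}a_ja_k
\cos\big(\omega y+l_{ij}-l_{ik}+\varphi_j(\kappa_i)-\varphi_k(\kappa_i)\big),
$$
$$
\omega=\frac{\kappa_j-\kappa_k}{(\kappa_i-\kappa_j)(\kappa_i-\kappa_k)} .
$$
Since $|\kappa_j-\kappa_k|=1$, the largest slope of this function is $a_ja_k/4$.
So (\ref{tune}) holds with $c=c_i$, provided that $a_j=a_k=2\sqrt\gamma$ and that
$\varphi_j(\kappa_i)-\varphi_k(\kappa_i)$ has one particular value modulo $2\pi$.
This value depends only on $i$, $\gamma$ and $l_{ij}-l_{ik}$.

Start on the interval $(-1,1)$ with all $a_j=2\sqrt\gamma$, prescribing
$W^\e=W$ at $\zeta=0$. Take $\varphi_2(0)=0$ and $\varphi_3(0)=\pi/2$. Choose
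$\varphi_1(0)$ so that (\ref{tune}) holds at $\kappa_3=1$, and $\varphi_4(0)$ so
that it holds at $\kappa_2=-1$.

Cross $\zeta=1$ by Lemma~4, giving the third wave a new amplitude $a$. The
amplitudes $a_1,a_2,a_4$ and the phases $\varphi_1(1),\varphi_2(1)$ do not depend
on $a$. By (\ref{ph}), the increment of $\varphi_1-\varphi_2$ over $(1,2)$ is
$$
{\rm const}-\frac{a^2}8\int_1^2\Big(\frac9{(\zeta+2)^2}-\frac4{(\zeta+1)^2}\Big)
d\zeta={\rm const}-\frac{a^2}{96}.
$$
Hence $a$ can be chosen so that (\ref{tune}) holds at $\kappa_4=2$. Cross this ray
by Lemma~4, with new amplitude zero, and continue to $\zeta=+\infty$ by Lemma~2.

The left side is treated in the same way. A new amplitude $a$ of the second wave
contributes $a^2/96$ to the increment of $\varphi_3-\varphi_4$ over $(-2,-1)$, so
(\ref{tune}) can be achieved at $\kappa_1=-2$.

For a sequence $\e\to0$ we thus obtain $C^m$ solutions $U=\e v$ of (\ref{sys}) on
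the whole half-plane $t<0$, with $|U|\le C\e$. On $x=0$,
$$
U_2=2\e\sqrt\gamma\,\cos\tau,\qquad U_3=2\e\sqrt\gamma\,\sin\tau,\qquad
\tau=-\e^{-2}\log|t| .
$$
So $U(0,t)$ has no limit. Since $U_t=AU_x$ and $\|A\|\le3$,
$$
|U_x(0,t)|\ge\frac{2\sqrt\gamma}{3\e|t|}.
$$

It remains to make the support compact. Let $\chi_2$ be a smooth cutoff equal to
$1$ on $[-2,2]$ and supported in $(-3,3)$. For large $L$ consider, at $t=-1$, the
smooth data
$$
\big(\chi_2(x/L)-\chi_2(8x/L)\big)\,U(x,-1).
$$
They vanish for $|x|\le L/4$. By (\ref{ss}) and Lemma~2 they satisfy
$|u|\le C\e$ and $|u_x|\le C/(\e L)$, with $C$ independent of $\e$ and $L$.
Because $A$ is even, the derivatives of $e_j\cdot u$ and $e_j\cdot u_x$ along the
$j$-th characteristics are $O(|u|^2|u_x|)$ and $O(|u||u_x|^2)$ respectively. So
these bounds persist, with a larger constant, for a time proportional to $L$.

For large $L$ we therefore get a compactly supported smooth solution $\tilde U$
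on $-1\le t\le0$. By finite speed of propagation, $\tilde U=U$ for
$L\le|x|\le3L/2$. The function equal to $U$ for $|x|\le3L/2$ and to $\tilde U$ for
$|x|\ge L$ is the required solution. This proves Theorem~2 and completes the
proof of Theorem~1.

\section{Concluding remarks}

The following questions are left open.

1. Can the data in Theorem~2 be taken $C^\infty$? In our construction this
corresponds to the limiting value $\gamma=1$, at which the periodic
characteristics cease to be hyperbolic.

2. The Dupin hypersurface used here is local. Does breaking occur for a closed
one? The homogeneous isoparametric hypersurfaces lead to $n$-wave systems
\cite{F95}, so the inhomogeneous isoparametric hypersurfaces are a natural first
test.

3. By Theorem~1, regularity is a stronger requirement than the Dupin condition
when $n\ge4$. It would be useful to express it through the Lie sphere invariants
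of \cite{F97}.

\end{document}
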